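\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\real}{\mathbb{R}}
\newcommand{\integer}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\supp}{\mathrm{supp}\,}

\begin{document}

\title[The Prime Orbit Theorem in finite-dimensional families]{The error term of the Prime Orbit Theorem\\ in finite-dimensional families\\ of expanding semiflows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the prime periodic orbits of suspension semiflows over an angle-multiplying map, with the roof function varying in a linear family with $d$ real-analytic directions. We assume only that no direction is cohomologous to a constant. For almost every member of any such family, the number of prime orbits with period at most $T$ is a finite sum of logarithmic integrals, up to an error whose best exponential rate is
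\[
\Bigl(\tfrac12+O\bigl((\log d)^{-1/3}\bigr)\Bigr)h,
\]
where $h$ is the topological entropy. Consequently the rate is exactly $h/2$ for a random series of infinitely many such directions, however fast its coefficients decay. For these roof functions the zeta function has only finitely many poles in $\Re s>h/2+\varepsilon$, for every $\varepsilon>0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi(T)$ count the prime periodic orbits with period at most $T$ of a weakly mixing hyperbolic flow with topological entropy $h$. Parry and Pollicott \cite{PP83} proved that $\pi(T)\sim e^{hT}/hT$. For geodesic flows on negatively curved surfaces, Pollicott and Sharp \cite{PS} obtained an exponentially small relative error from the estimates of Dolgopyat \cite{Dol}, with an unspecified rate. In constant curvature one has Huber's formula (see \cite{Buser}),
\begin{equation}\label{eq:huber}
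\pi(T)=\sum_{i=1}^{k}\int_1^T\frac{e^{\mu_it}}{t}\,dt+O(e^{\theta T}),
\end{equation}
with $\mu_1=h$ and $\theta=3h/4$.

Tsujii \cite{Ts18} asked whether such a formula survives without the algebraic structure. For suspension semiflows over $x\mapsto\ell x$ with a generic smooth roof function, he proved (\ref{eq:huber}) for
\[
\theta>\Bigl(1-\frac{1}{4\lceil\chi_{\max}/h\rceil}\Bigr)h,
\]
where $\chi_{\max}\ge h$ is the maximal Lyapunov exponent. We know of no better bound in the literature for these semiflows. It is never below $3h/4$, and it approaches $h$ as the expansion becomes less uniform.

The analogy with the Riemann hypothesis suggests the exponent $h/2$. On the spectral side, square-root cancellation of this kind was conjectured by Jakobson and Naud \cite{JN} for hyperbolic surfaces of infinite area, and it is discussed as a conjecture for generic partially expanding maps by Faure and Weich \cite{FW}. To prove it at frequency $b$, one has to show that distinct orbits do not interfere during a time which is an arbitrarily large multiple of $\log b$. Faure and Weich reached twice the Ehrenfest time. Gossart \cite{Gossart} treated Gaussian roof functions of finite smoothness up to a time $c\log b$, by perturbing each periodic orbit independently. For explicit gaps and for lower bounds in related problems, see \cite{CD} and \cite{Naud} respectively.

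Independent perturbation of orbits is impossible for the roof functions one meets in examples, such as trigonometric polynomials. There a fixed number of parameters has to control exponentially many orbits. In this paper we show that this is nevertheless enough. In \emph{every} linear family of analytic perturbations that is non-trivial in cohomology, the best exponent in (\ref{eq:huber}) is almost everywhere close to $h/2$. The discrepancy tends to zero with the dimension of the family, independently of which functions span it.

\section{The main results}

\subsection{Definitions}
Fix an integer $\ell\ge2$ and let $\tau(x)=\ell x$ on $S^1=\real/\integer$. We identify functions on $S^1$ with periodic functions on $\real$, and we write
\[
\varphi^{(n)}=\sum_{i=0}^{n-1}\varphi\circ\tau^i,\qquad I_n=\{0,1,\dots,\ell^n-1\}.
\]
For $u\in[0,1)$, the set $\tau^{-n}(u)$ consists of the points $(u+y)/\ell^n$ with $y\in I_n$. If $\varphi$ is a real $C^1$ function with topological pressure $P(\varphi)$, then
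\begin{equation}\label{eq:pressure}
\Bigl|\frac{d}{du}\varphi^{(n)}\Bigl(\frac{u+y}{\ell^n}\Bigr)\Bigr|\le\|\varphi'\|_\infty
\qquad\text{and}\qquad
\sum_{x\in\tau^{-n}(u)}e^{\varphi^{(n)}(x)}\le C_\varphi e^{nP(\varphi)}.
\end{equation}

Let $C^1_+$ be the set of positive $C^1$ functions on $S^1$. The prime periodic orbits $\gamma$ of the suspension semiflow with roof function $f\in C^1_+$ correspond to the periodic orbits of $\tau$. The orbit through a point $x$ of least period $n$ has period $|\gamma|=f^{(n)}(x)$. The topological entropy $h=h(f)$ is the solution of $P(-hf)=0$. It depends continuously on $f$, it is the abscissa of convergence of $\sum_\gamma e^{-s|\gamma|}$, and it satisfies $h\min f\le\log\ell\le h\max f$. We put $\pi(T)=\#\{\gamma:|\gamma|\le T\}$.

\begin{defn}
The \emph{error exponent} $\theta(f)$ is the infimum of the numbers $\theta>0$ for which there are finitely many complex numbers $c_i,\mu_i$ with
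\begin{equation}\label{eq:theta}
\pi(T)=\sum_ic_i\int_1^T\frac{e^{\mu_it}}{t}\,dt+O(e^{\theta T}).
\end{equation}
\end{defn}

\begin{defn}
A linear space $\cG$ of real-valued real-analytic functions on $S^1$ is \emph{effective} if none of its non-zero elements is cohomologous to a constant, that is, of the form $\psi\circ\tau-\psi+c$ with $\psi$ continuous and $c\in\real$.
\end{defn}

For example, any set of functions $\cos2\pi kx$, $\sin2\pi kx$ with $k>0$ and $\ell\nmid k$ spans an effective space. Some such assumption is needed, because adding a coboundary to $f$ does not change the periods.

\subsection{The zeta function}
For $\Re s>h$, put
\[
\zeta_f(s)=\prod_\gamma\bigl(1-e^{-s|\gamma|}\bigr)^{-1}=\exp\sum_{n\ge1}\frac{Z_n(s)}{n},
\qquad Z_n(s)=\sum_{x\in\Fix(\tau^n)}e^{-sf^{(n)}(x)}.
\]
For $f\in C^1_+$, this function extends meromorphically and without zeros to the half-plane $\Re s>0$, where $P(-\Re s\cdot f)<\log\ell$. (See \cite{Haydn,Ru90} and \cite[Ch.~10]{PP90}.)

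If the terms of $Z_n(s)$ had independent random phases, $|Z_n(s)|$ would be about $\exp(nP(-2\Re s\cdot f)/2)$. This decays precisely when $\Re s>h/2$, so one expects only finitely many poles in $\Re s>h/2+\varepsilon$.

\subsection{Asymptotics of the number of periodic orbits}

\begin{thm}\label{th:finite}
For each $\kappa>1$ there is a constant $C=C(\ell,\kappa)$ with the following property. Let $\cG$ be an effective space of finite dimension $d\ge2$, let $f_0$ be any real $C^1$ function, and put
\[
\varepsilon=C(\log d)^{-1/3}.
\]
Then Lebesgue almost every $f\in f_0+\cG$ with $0<\max f<\kappa\min f$ satisfies the following, where $h=h(f)$.
\begin{enumerate}
\item The function $\zeta_f$ has only finitely many poles in $\Re s>(\frac12+\varepsilon)h$.
\item If $\mu_1,\dots,\mu_k$ are these poles, repeated according to multiplicity, then
\[
\pi(T)=\sum_{i=1}^k\int_1^T\frac{e^{\mu_it}}{t}\,dt+O\bigl(e^{(\frac12+\varepsilon)hT}\bigr).
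\]
\item We have $\theta(f)\ge(\frac12-\varepsilon)h$.
\end{enumerate}
\end{thm}

The trigonometric polynomials of degree at most $d$ contain an effective space of dimension $d$. By Fubini's theorem, the conclusions therefore hold for almost every such polynomial with $0<\max f<\kappa\min f$.

With infinitely many parameters, the exponent is determined exactly.

\begin{thm}\label{th:infinite}
Let $g_1,g_2,\dots$ be linearly independent functions that span an effective space, and let $f_0$ be any real $C^1$ function. Let $t_1,t_2,\dots$ be independent real random variables with absolutely continuous laws such that
\[
f=f_0+\sum_{k\ge1}t_kg_k
\]
converges in $C^1$ almost surely. Then, almost surely on the event $\{f>0\}$, conclusions (1) and (2) of Theorem \ref{th:finite} hold for every $\varepsilon>0$, and
\[
\theta(f)=h(f)/2.
\]
Almost surely on the event that $f$ is positive and real-analytic, $\zeta_f$ has infinitely many poles in $\Re s>\sigma$ for every $\sigma<h(f)/2$.
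\end{thm}

\begin{rem}
No lower bound is imposed on the size of the $t_k$, and the span of the $g_k$ need not be dense. For instance, $f$ may be an entire function with an arbitrarily lacunary Fourier series. Since $f_0$ is arbitrary, the equality $\theta(f)=h(f)/2$ is prevalent, in the sense of \cite{HSY}, among the positive elements of any Banach space that is continuously embedded in $C^1$ and contains the $g_k$.
\end{rem}

\begin{rem}
We do not prove that $\theta(f)=h(f)/2$ almost everywhere in a family of fixed finite dimension, nor for any individual $f$. Also, the conditions on $f$ in \cite{Ts18} are open and dense, whereas ours hold on sets of full measure.
\end{rem}

The proof rests on a deterministic statement, Theorem \ref{th:sep}. It says, in a mean sense, that the Birkhoff sums of $d$ analytic functions, known to precision $e^{-\eta n}$, almost determine an orbit of length $n$ when $d$ is large in terms of $\eta$. Section \ref{sec:trans} derives from analyticity a transversality property of the family. Section \ref{sec:sep} turns this into an uncertainty principle with square-root cancellation and deduces Theorem \ref{th:sep}. Sections \ref{sec:upper} and \ref{sec:lower} give the upper and lower bounds, and Section \ref{sec:end} completes the proofs.

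Throughout, $\cG$ is effective of dimension $d\ge2$, and $G=(g_1,\dots,g_d):S^1\to\real^d$ is given by a basis of $\cG$. Multiplicative constants $C$ may depend on $G$, $d$ and all other fixed data. Constants that enter lower bounds on $d$ depend only on the quantities indicated.

\section{The transversality condition}\label{sec:trans}

Let $\integer_\ell=\varprojlim\integer/\ell^j\integer$. For $y\in\integer_\ell$ and $u\in\real$, put
\[
S_j(y,u)=\frac{d}{du}G^{(j)}\Bigl(\frac{u+y}{\ell^j}\Bigr)=\sum_{t=1}^j\ell^{-t}G'\Bigl(\frac{u+y}{\ell^t}\Bigr)\in\real^d .
\]
In the $t$-th term, $y$ is read modulo $\ell^t$. The limit $S(y,u)$ as $j\to\infty$ exists uniformly for $u$ in a complex strip around $\real$, and $S-S_j=O(\ell^{-j})$ there.

The first lemma is a case of the transversality theorem of Gao and Shen \cite{GS}. For a linear map it has a short proof, which we include.

\begin{lem}\label{lm:distinct}
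If $c\in\real^d\setminus\{0\}$ and $y\ne y'$, the analytic functions $c\cdot S(y,\cdot)$ and $c\cdot S(y',\cdot)$ on $\real$ are different.
\end{lem}

\begin{proof}
Let $g=c\cdot G$ and, for $\ell\nmid k$, let $a_k=\sum_{i\ge0}\hat g(k\ell^i)$. If all $a_k$ vanished, the analytic function $\psi$ with $\hat\psi(k\ell^i)=\sum_{i'>i}\hat g(k\ell^{i'})$ would satisfy $g=\psi\circ\tau-\psi+\hat g(0)$. Hence $a_k\ne0$ for some $k$.

The function $c\cdot S(y,\cdot)$ is almost periodic. For $t\ge1$, its Fourier--Bohr coefficient at the frequency $\lambda=k/\ell^t$ is $2\pi i\lambda\,a_k\,e^{2\pi i\lambda y}$. If the two functions were equal, we would have $k(y-y')\equiv0\bmod\ell^t$ for all $t$. As $\integer_\ell$ is torsion-free, this gives $y=y'$.
\end{proof}

The next proposition says that the points $S_j(y,u)$ do not accumulate on any affine hyperplane. For one fixed $c$, this is the partial captivity condition of Faure \cite{Faure}, which is close to the transversality condition of \cite{Ts08} and is generic among smooth functions \cite{NTW}. We need it for all $c$ at once. The proof passes to a stationary process, in the manner of Furstenberg \cite{Furst}.

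\begin{prop}\label{pr:hyperplane}
For every $\eta>0$ there is $C>0$ such that
\[
\#\{y\in I_j:\ |c\cdot S_j(y,u)-v|\le\ell^{-j}\}\le Ce^{\eta j}
\]
for all unit vectors $c\in\real^d$ and all $u\in[0,1]$, $v\in\real$ and $j\ge0$.
\end{prop}

\begin{proof}
Suppose not. Then, along a sequence $j\to\infty$, there are $c_j\to c$, $u_j$ and $v_j$ for which the set $E_j$ in question has at least $e^{\eta j}$ elements.

\emph{Step 1: a stationary process.}
Let $\sigma$ be the left shift on $\Sigma=I_1^{\integer}$. For $\omega\in\Sigma$, put
\[
u(\omega)=\sum_{t\le0}\omega_t\ell^{t-1}\in[0,1],\qquad y(\omega)=\sum_{t\ge1}\omega_t\ell^{t-1}\in\integer_\ell,
\]
and $V(\omega)=c\cdot S(y(\omega),u(\omega))$. The function $V$ is continuous, and
\begin{equation}\label{eq:cocycle}
V(\sigma\omega)=\ell V(\omega)-c\cdot G'(u(\sigma\omega)).
\end{equation}

For given $j$, choose $\omega$ at random as follows. Its non-positive coordinates are fixed with $u(\omega)=u_j$, and $y=y(\omega)$ is uniform in $E_j$. For $0\le t<j$, the quantity $V_t=\ell^t(v_j-c_j\cdot S_t(y,u_j))$ depends only on $\omega_1,\dots,\omega_t$, and
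\[
|V_t-V(\sigma^t\omega)|\le C\ell^{t-j}+C|c_j-c|.
\]
Choose $t$ uniformly and independently of $\omega$. Along a subsequence, the law of $(\sigma^t\omega,V_t)$ converges to the law of $(\omega,V(\omega))$, where now $\omega$ is distributed by a $\sigma$-invariant measure $\nu$.

Write $\Ent$ for Shannon entropy. For finite $j$, the entropy of the first coordinate of $\sigma^t\omega$, given its non-positive coordinates and $V_t$, is at least
\[
\frac1j\sum_{t=0}^{j-1}\Ent(\omega_{t+1}\mid\omega_1,\dots,\omega_t)=\frac{\log\#E_j}{j}\ge\eta.
\]
This conditional entropy is upper semicontinuous under weak convergence, since it is an infimum over finite partitions whose boundaries are null for the limit. Let $\cF$ be the $\sigma$-algebra generated by $(\omega_t)_{t\le0}$ and $V$. We conclude that
\[
H_0:=\Ent_\nu(\omega_1\mid\cF)>0.
\]
Invariant sets belong to $\cF$ modulo $\nu$. Hence $H_0$ is the average of the same quantity over the ergodic components, and we may assume that $\nu$ is ergodic.

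By (\ref{eq:cocycle}), $\sigma^{-1}\cF$ is generated by $\cF$ and $\omega_1$. So the conditional information of $Y_n=(\omega_1,\dots,\omega_n)$ given $\cF$ is a Birkhoff sum of a function with mean $H_0$. It follows that $\Ent(Y_n\mid\cF)=nH_0$ and, by the ergodic theorem, that the conditional measures of $\nu$ given $\cF$ have no atoms.

\emph{Step 2: two estimates on an entropy.}
Let $\omega,\omega'$ have law $\nu$ and be conditionally independent copies over $\cF$. They have the same non-positive coordinates, hence the same $u$, and the same $V$. Their values $y,y'$ differ almost surely. Put $U_n=(\omega_{1-n},\dots,\omega_0)$ and $Y_n'=(\omega_1',\dots,\omega_n')$, and let $h_\nu$ be the entropy of $\nu$. Then
\[
\Ent(U_n,Y_n,Y_n')\ge\Ent(U_n,Y_n)+\Ent(Y_n'\mid\omega)\ge2nh_\nu+nH_0,
\]
whereas $\Ent(Y_n,Y_n')\le2nh_\nu+o(n)$. Therefore
\begin{equation}\label{eq:entlow}
\Ent(U_n\mid Y_n,Y_n')\ge nH_0-o(n).
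\end{equation}

On the other hand, $\Delta=c\cdot S(y,\cdot)-c\cdot S(y',\cdot)$ vanishes at $u$, and by Lemma \ref{lm:distinct} it vanishes to finite order. Let $\Omega_Q$ be the event that $\partial^k\Delta(u)=0$ and $|\partial^{k+1}\Delta(u)|\ge1/Q$ for some $0\le k\le Q$. Its probability tends to $1$ as $Q\to\infty$.

The pair $(Y_n,Y_n')$ determines the function $\Delta_n=c\cdot S_n(y,\cdot)-c\cdot S_n(y',\cdot)$. In the $C^{Q+2}$ norm, $\Delta_n$ is $O_Q(1)$ and $\Delta-\Delta_n$ is $O_Q(\ell^{-n})$. Cut $[0,1]$ into $O_Q(1)$ intervals on which each $\partial^{k+1}\Delta_n$, $k\le Q$, varies by less than $1/(4Q)$. On $\Omega_Q$, for large $n$ and some $k\le Q$, we have $\partial^k\Delta_n(u)=O_Q(\ell^{-n})$, while $|\partial^{k+1}\Delta_n|\ge1/(4Q)$ on the whole interval containing $u$. Thus $(Y_n,Y_n')$ confines $u$ to $O_Q(1)$ intervals of length $\ell^{-n}$, and so confines $U_n$ to $O_Q(1)$ values. Hence
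\[
\Ent(U_n\mid Y_n,Y_n')\le O_Q(1)+\bigl(1-\mathrm{Prob}(\Omega_Q)\bigr)\,n\log\ell.
\]
For large $Q$ this contradicts (\ref{eq:entlow}).
\end{proof}

\section{Separation of Birkhoff sums}\label{sec:sep}

\subsection{The statement}
Let $\xi$ be a standard Gaussian vector in $\real^d$. For a finite set $\Omega$, a map $v:\Omega\to\real^d$ and a weight $a:\Omega\to[0,\infty)$, put
\[
\|a\|_v=\Bigl(\E\,\Bigl|\sum_{x\in\Omega}a(x)e^{i\xi\cdot v(x)}\Bigr|^4\Bigr)^{1/4}.
\]
This is subadditive in $a$ and unchanged if a constant is added to $v$. Expanding the power, we get
\[
\|a\|_v^4=\sum_{x_1,\dots,x_4}a(x_1)\cdots a(x_4)\,e^{-|v(x_1)+v(x_2)-v(x_3)-v(x_4)|^2/2}.
\]
As in the majorant principle of Hardy and Littlewood, the positivity of the terms gives the following.
\begin{itemize}
\item[(N1)] $\|a\|_{Rv}$ is non-decreasing in $a$ and non-increasing in $R>0$.
\item[(N2)] If $|v-v'|\le M$ on $\Omega$, then $\|a\|_{2v}\le e^{4M^2}\|a\|_{v'}$.
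\end{itemize}
Expanding the second moment in the same way, we get
\begin{itemize}
\item[(N3)] the sum of $a(x)a(x')$ over the pairs with $|v(x)-v(x')|\le1$ is at most $2\|a\|_v^2$.
\end{itemize}

\begin{thm}\label{th:sep}
For $\Lambda>0$ there is $C_0=C_0(\ell,\Lambda)$ with the following property. Suppose that $0<\eta<1$ and $d\ge\exp(C_0\eta^{-3})$. Let $\varphi$ be a real $C^1$ function with $|\varphi|\le\Lambda$. Then there is $C>0$ such that
\[
\bigl\|e^{\varphi^{(n)}}\mathbf 1_\Omega\bigr\|_{RG^{(n)}}\le C\exp\Bigl(\bigl(\tfrac12P(2\varphi)+\eta\bigr)n\Bigr)
\]
whenever $n\ge1$, $R\ge e^{\eta n}$, and $\Omega$ is either $\Fix(\tau^n)$ or $\tau^{-n}(u)$ for some $u\in S^1$.
\end{thm}

Up to the factor $Ce^{\eta n}$, the right hand side is the contribution of the diagonal terms.

\subsection{An uncertainty principle}
For non-empty sets $X,Y\subset I_w$ and $u\in[0,1]$, consider the random matrix
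\[
M_\xi(X,Y;u)=\bigl(\exp(i\,x\,\xi\cdot S_w(y,u))\bigr)_{x\in X,\ y\in Y}.
\]
Let $N_j^-(X)$ be the largest number of elements of $X$ in an interval $[m\ell^j,(m+1)\ell^j)$ with $m\in\integer$. Let $N_j^+(Y)$ be the largest number of elements of $Y$ in a residue class modulo $\ell^j$. Put
\[
N(X,Y)=\max_{0\le j\le w}N_j^-(X)\,N_j^+(Y).
\]
If the digits of $X$ and $Y$ branch at one and the same constant rate, then $N(X,Y)\approx\#X\approx\#Y$, and the next estimate expresses square-root cancellation. It is a fractal uncertainty principle in the sense of \cite{DZ,BD}. For results on random Cantor sets, see \cite{EH}.

\begin{prop}\label{pr:fup}
There is a constant $C$, independent of $w\ge1$, $u$, $X$ and $Y$, such that the $\ell^2$ operator norm satisfies
\[
\E\,\|M_\xi(X,Y;u)\|^{2d}\le C\ell^{3w}N(X,Y)^d.
\]
\end{prop}

\begin{proof}
We use a fact about Gram--Schmidt orthogonalization with pivoting. Given $p\le d$ vectors in $\real^d$, order them \emph{greedily}: at each step take a vector farthest from the span of those already taken, and let $r_1\ge\dots\ge r_p$ be the successive distances. The reordered matrix is $Q\,\mathrm{diag}(r_a)\,U$, where $Q$ has orthonormal columns and $U$ is unipotent upper triangular with entries bounded by $1$. Hence $r_a$ is comparable to the $a$-th singular value of the matrix, with constants depending only on $d$.

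Write $S(y)=S_w(y,u)$ and $M=M_\xi(X,Y;u)$. For $(y_1,\dots,y_d)\in Y^d$, put $V_a=S(y_a)-S(y_{a-1})$, with $y_0=y_d$. Since $\sum_aV_a=0$,
\[
\E\|M\|^{2d}\le\E\,\mathrm{Tr}\,(MM^*)^d=\sum_{(x_a)\in X^d}\ \sum_{(y_a)\in Y^d}\exp\Bigl(-\frac12\Bigl|\sum_{a<d}(x_a-x_d)V_a\Bigr|^2\Bigr).
\]
As $\ell^{2dw}e^{-w^2/2}$ is bounded, it suffices to count the solutions of
\begin{equation}\label{eq:count}
\Bigl|\sum_{a<d}(x_a-x_d)V_a\Bigr|\le w.
\end{equation}

Let $s_1\ge\dots\ge s_{d-1}$ be the singular values of $(V_1,\dots,V_{d-1})$, and let $C_1$ be a uniform upper bound for them. The vectors
\[
W_a=V_1+\dots+V_a=S(y_a)-S(y_d),\qquad a<d,
\]
form a matrix with comparable singular values. Let $j_a$ be the largest integer $j\in[0,w]$ with $s_a\le C_1\ell^{-j}$. At the cost of a factor $Cw^{d}$, we fix the integers $j_a$ and the greedy orderings of both $(V_a)$ and $(W_a)$. At the cost of a factor $\ell^{2w}$, we fix $x_d$ and $y_d$.

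Choose the other $y$'s in the greedy order of $(W_a)$. At the $a$-th step, $S(y)$ lies within $C\ell^{-j_a}$ of the affine span of the points already chosen, and this span is contained in a hyperplane. Since $S(y)=S_{j_a}(y,u)+O(\ell^{-j_a})$, Proposition \ref{pr:hyperplane} leaves at most $C\ell^{w/2d}$ possibilities for $y$ modulo $\ell^{j_a}$. So there are at most $C\ell^{w/2d}N^+_{j_a}(Y)$ choices.

Next choose the other $x$'s in the reverse of the greedy order of $(V_a)$. To choose the coefficient of the $a$-th vector, project (\ref{eq:count}) to the orthogonal complement of the first $a-1$ vectors. The later coefficients are already fixed. If $j_a<w$, the $a$-th coefficient is thus confined to an interval of length $2w/r_a\le Cw\ell^{j_a}$. If $j_a=w$, the last bound holds trivially. So there are at most $CwN^-_{j_a}(X)$ choices.

Altogether, (\ref{eq:count}) has at most $Cw^{2d}\ell^{5w/2}N(X,Y)^{d-1}$ solutions.
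\end{proof}

\subsection{Choice of the scale}
Proposition \ref{pr:fup} is lossy when $X$ and $Y$ branch at different rates, and the branching rate does vary along an orbit. But (N1) allows us to lower the frequency $R$ to a scale at which the rate is locally almost constant. The existence of such a scale is an elementary case of quantitative differentiation (compare \cite{Dor}).

\begin{lem}\label{lm:scale}
Let $J\ge3$ be an integer, $N_0=J^{2J^2}$, and let $n$ be a multiple of $N_0$. If $H:[0,n]\to\real$ is $L$-Lipschitz, there is a power $K$ of $J$ with $J\le K\le N_0/J$ such that, with $w=n/K$, the numbers
\[
D_i=\max_{0\le j\le w}\bigl|H((i-3)w+j)-H((i-3)w)-H((i-1)w+j)+H((i-1)w)\bigr|
\]
satisfy $\sum_{i=3}^KD_i\le10Ln/J$.
\end{lem}

\begin{proof}
Let $H_a$ be the piecewise affine interpolation of $H$ on $J^a$ equal intervals. The derivatives $H_a'$ form a martingale bounded by $L$. By orthogonality of its increments, some odd $a<2J^2$ satisfies $\int|H_{a+1}'-H_{a-1}'|^2\le L^2n/J^2$. Then $\int|H_{a+1}'-H_{a-1}'|\le Ln/J$. Put $K=J^a$, so that $|H-H_{a+1}|\le Lw/J$.

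If $H_{a-1}$ is affine on $[(i-3)w,iw]$, then $D_i$ is at most $4Lw/J$ plus the integral of $|H_{a+1}'-H_{a-1}'|$ over the first and last thirds of this interval. These indices contribute at most $6Ln/J$. There are at most $2K/J$ other indices, and each has $D_i\le2Lw$.
\end{proof}

\subsection{Proof of Theorem \ref{th:sep}}
Put $P=P(2\varphi)$, $L=1+\log\ell+4\Lambda$, $J=\lceil12L/\eta\rceil$ and $N_0=J^{2J^2}$. For suitable $C_0$ we have $d\ge2N_0$. We may suppose that $n$ is large. We first treat $\Omega=\tau^{-n}(u)$, with $u\in[0,1)$ and $n$ a multiple of $N_0$.

\emph{Step 1: classes of orbits.}
A point $x\in\Omega$ is described by digits $\omega_1,\dots,\omega_n\in I_1$, through $x_0=u$, $x_t=(x_{t-1}+\omega_t)/\ell$ and $x_n=x$. Its \emph{profile} is
\[
H_x(t)=tP-2\sum_{t'=1}^t\varphi(x_{t'}),
\]
interpolated linearly to an $L$-Lipschitz function on $[0,n]$. By the Arzel\`a--Ascoli theorem, $\Omega$ splits into a bounded number of classes, in each of which the profiles differ by at most $\delta=n/N_0$. It suffices to treat one class $\Omega'$. Let $H$ be the profile of one of its members. On $\Omega'$,
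\begin{equation}\label{eq:weight}
e^{\varphi^{(n)}(x)}\le\exp\bigl((nP-H(n)+\delta)/2\bigr).
\end{equation}

The number of strings $(\omega_{t+1},\dots,\omega_{t+j})$ occurring in $\Omega'$ is at most
\begin{equation}\label{eq:strings}
C\exp\bigl(H(t+j)-H(t)+2\delta\bigr).
\end{equation}
Indeed, by the first part of (\ref{eq:pressure}), the point $x'\in\tau^{-j}(0)$ with these digits satisfies $2\varphi^{(j)}(x')\ge jP-H(t+j)+H(t)-2\delta-C$. The second part of (\ref{eq:pressure}) bounds the number of such points.

Take $K$ and $w$ from Lemma \ref{lm:scale}, and group the digits into blocks
\[
y_i=\sum_{j=1}^w\omega_{(i-1)w+j}\,\ell^{j-1}\in I_w,\qquad1\le i\le K.
\]
Let $Y_i$ be the set of values of $y_i$ on $\Omega'$, and let $\Omega''\supset\Omega'$ be the subset of $\Omega$ that corresponds to $Y_1\times\dots\times Y_K$. Apply (\ref{eq:strings}) to the first $j$ digits of $y_{i-2}$ and to the last $w-j$ digits of $y_i$. This gives
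\[
N_i:=N(Y_{i-2},Y_i)\le C\exp\bigl(H(iw)-H((i-1)w)+D_i+4\delta\bigr).
\]
Since $w\le n/J$ and $K\delta\le n/J$, it follows that
\begin{equation}\label{eq:prodN}
\prod_{i=3}^KN_i\le C\exp\bigl(H(n)+16Ln/J\bigr).
\end{equation}

\emph{Step 2: a product of matrices.}
Choose $y_0,y_{-1}\in I_w$ with $|u-y_0\ell^{-w}-y_{-1}\ell^{-2w}|\le\ell^{-2w}$. For $1\le i\le K$ we have
\[
x_{iw}=\frac{x_{(i-1)w}+y_i}{\ell^w},\qquad x_{(i-1)w}=y_{i-1}\ell^{-w}+y_{i-2}\ell^{-2w}+O(\ell^{-2w}).
\]
Also $G^{(n)}(x)=\sum_iG^{(w)}(x_{iw})$. The function $S_w(y,\cdot)$ and its derivative are uniformly bounded, and $K\le N_0$. So Taylor's formula shows that $\ell^{2w}G^{(n)}(x)$ differs by a bounded amount from
\[
v(x)=\sum_{i=1}^K\Bigl(\Phi(y_{i-1},y_i)+y_{i-2}\,S_w(y_i,y_{i-1}\ell^{-w})\Bigr),
\]
where $\Phi(z,y)=\ell^{2w}G^{(w)}((z\ell^{-w}+y)/\ell^w)$. Since $R\ge e^{\eta n}\ge2\ell^{2w}$, properties (N1) and (N2) give
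\[
\|\mathbf 1_{\Omega'}\|_{RG^{(n)}}\le C\|\mathbf 1_{\Omega''}\|_v.
\]

We now sum $e^{i\xi\cdot v(x)}$ over $y_K,y_{K-1},\dots$ in turn. Put $F_K=1$ on $Y_{K-1}\times Y_K$. For $3\le i\le K$, define $F_{i-1}$ on $Y_{i-2}\times Y_{i-1}$ by
\[
F_{i-1}(z',z)=\sum_{y\in Y_i}e^{\sqrt{-1}\,z'\,\xi\cdot S_w(y,z\ell^{-w})}\,e^{\sqrt{-1}\,\xi\cdot\Phi(z,y)}F_i(z,y).
\]
For fixed $z$, the factor containing $\Phi$ is a unitary multiplier. Hence $\|F_{i-1}\|_2\le m_i\|F_i\|_2$, where
\[
m_i=\max_{z\in I_w}\|M_\xi(Y_{i-2},Y_i;z\ell^{-w})\|.
\]
We have $\|F_K\|_2\le\ell^w$, and therefore
\[
\Bigl|\sum_{x\in\Omega''}e^{i\xi\cdot v(x)}\Bigr|\le\|F_2\|_1\le\ell^w\|F_2\|_2\le\ell^{2w}m_3\cdots m_K .
\]
Proposition \ref{pr:fup} gives $\E\,m_i^{2d}\le C\ell^{4w}N_i^d$. As $d\ge2K$, H\"older's inequality yields
\[
\|\mathbf 1_{\Omega''}\|_v\le\ell^{2w}\prod_{i=3}^K(\E\,m_i^{2d})^{1/2d}\le C\ell^{3w}\prod_{i=3}^KN_i^{1/2}.
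\]
Combining this with (\ref{eq:weight}) and (\ref{eq:prodN}), we see that $H(n)$ cancels:
\[
\bigl\|e^{\varphi^{(n)}}\mathbf 1_{\Omega'}\bigr\|_{RG^{(n)}}\le C\exp\bigl(nP/2+12Ln/J\bigr)\le Ce^{(P/2+\eta)n}.
\]

\emph{Step 3: the remaining cases.}
For general $n$, write $n=n'+r$ with $N_0\mid n'$ and $0\le r<N_0$. Then $\tau^{-n}(u)$ is the union of $\ell^r$ sets $\tau^{-n'}(u')$. On each of them, $G^{(n)}-G^{(n')}$ is constant and $\varphi^{(n)}-\varphi^{(n')}$ is bounded. So the estimate holds for all $n$.

Finally, cut $[0,1)$ into $\lceil e^{\eta n}\rceil$ equal intervals. Each $x\in\Fix(\tau^n)$ satisfies $x=(x+y)/\ell^n$ for some $y\in I_n$. For the points $x$ in the interval with left end $u$, the map $x\mapsto(u+y)/\ell^n$ is an injection into $\tau^{-n}(u)$. By (\ref{eq:pressure}), it changes $G^{(n)}$ and $\varphi^{(n)}$ by $O(e^{-\eta n})$. Using (N1) and (N2) and summing over the intervals, we get the bound $Ce^{(P/2+2\eta)n}$ for $\Omega=\Fix(\tau^n)$ and $R\ge2e^{\eta n}$. Replacing $\eta$ by $\eta/2$ finishes the proof.\qed

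\section{The upper bound}\label{sec:upper}

For $0<\varepsilon<1/6$, we consider the following condition on $f\in C^1_+$.
\begin{itemize}
\item[$(A_\varepsilon)$] For some $k_0\ge1$, we have $\displaystyle\sum_{k\ge k_0}k^{-1-\varepsilon}\sum_{n\ge1}\sup_{Q_k}|Z_n|<\infty$, where
\[
Q_k=\{s:\ (\tfrac12+\varepsilon)h(f)\le\Re s\le2h(f),\ k\le\Im s\le k+1\}.
\]
\end{itemize}

\begin{prop}\label{pr:A}
There is $C_1=C_1(\ell,\kappa)$ such that, if $d\ge\exp(C_1\varepsilon^{-3})$, almost every $f\in f_0+\cG$ with $0<\max f<\kappa\min f$ satisfies $(A_\varepsilon)$.
\end{prop}

The claim is local. So we fix $f_*\in f_0+\cG$ with $0<\max f_*<\kappa\min f_*$, and consider $f_\bt=f_*+\bt\cdot G$ for $\bt\in\real^d$ near $0$. In the proof we write $h=h(f_*)$ and $\lambda=\kappa^{-1}\log\ell$, so that $\lambda\le hf_*\le\kappa\log\ell$. Let $\chi\ge0$ be a smooth function on $\real^d$ with $\chi(0)>0$ and with support in a sufficiently small ball around $0$. Put
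\[
\sigma_0=(1+\varepsilon)h/2,\qquad c=\varepsilon\lambda/4,\qquad\eta=c/100.
\]
Then $P(-2\sigma_0f_*)\le-4c$. We take $C_1$ so large that Theorem \ref{th:sep} applies to this $\eta$ and to $\varphi=-\sigma_0f_*$.

\subsection{Averaging over the parameters}

\begin{lem}\label{lm:mean}
Let $\Omega$ be $\Fix(\tau^n)$ or $\tau^{-n}(u)$, and let $a:\Omega\to\mathbb C$ satisfy $|a|\le1$. If $s=\sigma+ib$ with $\sigma_0\le\sigma\le4h$ and $|b|\ge e^{2\eta n}$, then
\[
\int\chi(\bt)\Bigl|\sum_{x\in\Omega}a(x)e^{-sf_\bt^{(n)}(x)}\Bigr|^2d\bt\le Ce^{-2cn}.
\]
\end{lem}

\begin{proof}
Expand the square, and put $v=G^{(n)}(x)$ and $v'=G^{(n)}(x')$. The term indexed by $(x,x')$ is bounded by $e^{\varphi^{(n)}(x)+\varphi^{(n)}(x')}$ times
\[
\Bigl|\int\chi(\bt)e^{-\sigma\bt\cdot(v+v')}e^{-ib\,\bt\cdot(v-v')}d\bt\Bigr|\le C_Nn^Ne^{\eta n}\bigl(1+|b||v-v'|\bigr)^{-N}.
\]
This holds for every $N\ge0$ by integration by parts, as $\supp\chi$ is small. By (N3) and Theorem \ref{th:sep}, the pairs with $|v-v'|\le e^{-\eta n}$ contribute at most $Ce^{(-4c+3\eta)n}$. The other pairs contribute at most $C_Nn^N\ell^{2n}e^{(1-N)\eta n}$, and we take $N$ large.
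\end{proof}

\subsection{Transfer operators}
Lemma \ref{lm:mean} covers the times $n\le(\log|b|)/2\eta$. For longer times we use the operators
\[
\cL_sF(u)=\sum_{a\in I_1}e^{-sf_\bt((u+a)/\ell)}F\Bigl(\frac{u+a}{\ell}\Bigr)
\]
on the Sobolev space $H^1=H^1([0,1])$. They depend holomorphically on $s$. Let $A_n(s)$ be the norm of $\cL_s^n:H^1\to L^2$, and let $B_n(s)$ be the norm of $\cL_s^n:H^1\to H^1$. The third estimate below is a version of Ruelle's lemma \cite{Ru90}.

\begin{lem}\label{lm:operator}
For $\Re s\ge\sigma_0$ and $\bt\in\supp\chi$, we have
\begin{align}
A_n(s)^2&\le C\|\cL_s^n\mathbf 1\|_{L^2}^2+C\int_0^1\|\cL_s^n\mathbf 1_{[z,1]}\|_{L^2}^2\,dz,\label{eq:A}\\
B_n(s)&\le C|s|\sum_{j=0}^n\ell^{-j/2}A_{n-j}(s),\label{eq:B}\\
|Z_n(s)|&\le C|s|\sum_{j=0}^ne^{-cj}B_{n-j}(s).\label{eq:Z}
\end{align}
\end{lem}

\begin{proof}
The first estimate follows from $F=F(0)+\int_0^1F'(z)\mathbf 1_{[z,1]}\,dz$.

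For $y\in I_j$, put $E_{j,y}(u)=\exp\bigl(-sf_\bt^{(j)}((u+y)/\ell^j)\bigr)$. By (\ref{eq:pressure}) and the smallness of $\supp\chi$,
\begin{equation}\label{eq:E}
\sum_{y\in I_j}\|E_{j,y}\|_\infty^2\le Ce^{-2cj},\qquad\|E_{j,y}\|_{H^1}\le C|s|\,\|E_{j,y}\|_\infty.
\end{equation}
The Cauchy--Schwarz inequality then gives $\|\cL_s^j\|_{L^2\to L^2}\le C\ell^{j/2}$. So (\ref{eq:B}) follows from the identity
\[
(\cL_s^nF)'=\ell^{-n}\cL_s^n(F')-s\sum_{j=1}^n\ell^{-j}\cL_s^j\bigl(f_\bt'\cdot\cL_s^{n-j}F\bigr).
\]

For (\ref{eq:Z}), let $p_{j,y}=y/(\ell^j-1)\in[y\ell^{-j},(y+1)\ell^{-j}]$ for $j\ge1$, and let $p_{0,0}=0$. Put
\[
T_j=\sum_{y\in I_j}(\cL_s^{n-j}E_{j,y})(p_{j,y}).
\]
Then $|T_0|\le CB_n(s)$ and $T_n=Z_n(s)+e^{-snf_\bt(0)}$. The last term is $O(e^{-cn})$ by (\ref{eq:E}). Since $\cL_sE_{j-1,y}=\sum_{a\in I_1}E_{j,\ell y+a}$, we have
\[
T_j-T_{j-1}=\sum_{y\in I_j}\Bigl((\cL_s^{n-j}E_{j,y})(p_{j,y})-(\cL_s^{n-j}E_{j,y})(p_{j-1,\lfloor y/\ell\rfloor})\Bigr).
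\]
The two points in each term are within $\ell^{1-j}$ of each other, and functions in $H^1$ are $\frac12$-H\"older. Hence, by (\ref{eq:E}) and the Cauchy--Schwarz inequality,
\[
|T_j-T_{j-1}|\le C|s|B_{n-j}(s)\,\ell^{-j/2}\sum_{y\in I_j}\|E_{j,y}\|_\infty\le C|s|B_{n-j}(s)e^{-cj}.
\]
Summing over $j$ gives (\ref{eq:Z}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:A}]
Let $s$ be as in Lemma \ref{lm:mean}. That lemma, (\ref{eq:A}), (\ref{eq:B}) and $e^c<\ell^{1/2}$ give
\[
\int\chi\,B_n(s)\,d\bt\le C|s|e^{-cn},\qquad\int\chi\,|Z_n(s)|\,d\bt\le Ce^{-cn}.
\]
Put $n_k=\lfloor(\log k)/3\eta\rfloor$ and
\[
Q_k'=\{s:\ (\tfrac12+\tfrac34\varepsilon)h\le\Re s\le3h,\ k\le\Im s\le k+1\}.
\]
This rectangle contains the rectangle $Q_k$ of $f_\bt$ for $\bt\in\supp\chi$. For large $k$ and $n\le n_k$, the two estimates hold on a neighborhood of $Q_k'$ of fixed width. By Cauchy's formula,
\[
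\int\chi\,\sup_{Q_k'}B_n\,d\bt\le Cke^{-cn},\qquad\int\chi\,\sup_{Q_k'}|Z_n|\,d\bt\le Ce^{-cn}.
\]
Therefore, for almost every $\bt$ near $0$, both of the series
\[
\sum_kk^{-3}\sum_{n\le n_k}e^{cn/2}\sup_{Q_k'}B_n\qquad\text{and}\qquad\sum_kk^{-1-\varepsilon}\sum_{n\le n_k}\sup_{Q_k'}|Z_n|
\]
converge. Fix such a $\bt$, and let $k$ be large. On $Q_k'$ we have $B_n\le k^3e^{-cn/2}$ for $n\le n_k$. Since $cn_k\ge30\log k$, this gives $B_{n_k}\le e^{-cn_k/4}$. By submultiplicativity, $B_n\le k^3e^{-cn/4}$ for all $n$. Now (\ref{eq:Z}) gives $|Z_n|\le Ck^4e^{-cn/4}$ on $Q_k'$. So $\sum_{n>n_k}\sup_{Q_k'}|Z_n|$ is bounded in $k$, and $(A_\varepsilon)$ follows.
\end{proof}

\subsection{From the zeta function to the counting function}

\begin{lem}\label{lm:count}
If $f$ satisfies $(A_\varepsilon)$, then conclusions (1) and (2) of Theorem \ref{th:finite} hold with any number $\varepsilon'\ge3\varepsilon$ in place of $\varepsilon$.
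\end{lem}

\begin{proof}
Here $h=h(f)$ and $\zeta=\zeta_f$. The series $\sum Z_n/n$ converges locally uniformly on $\bigcup_{k\ge k_0}Q_k$ and on its mirror image, so $\zeta$ has no poles in their interiors. This proves (1).

Choose $\sigma$ strictly between $(\frac12+\varepsilon)h$ and $(\frac12+2\varepsilon)h$ such that no pole lies on $\Re s=\sigma$. Let $\mu_i$ be the poles to the right of this line. Let $\Lambda_k$ be the supremum of $|\zeta'/\zeta|$ on $\{\sigma\le\Re s\le3h/2,\ k\le|\Im s|\le k+1\}$. By Cauchy's estimate, $\sum_{k>k_0}k^{-1-\varepsilon}\Lambda_k<\infty$.

Let $\Psi(T)$ be the sum of $|\gamma|$ over the pairs $(\gamma,m)$ with $m\ge1$ and $m|\gamma|\le T$. For $0<\delta<1$, Perron's formula gives
\[
\Psi_\delta(T):=\frac1\delta\int_T^{T+\delta}\Psi(t)\,dt=\frac{-1}{2\pi i}\int_{\Re s=3h/2}\frac{\zeta'(s)}{\zeta(s)}\,e^{sT}\,\frac{e^{s\delta}-1}{\delta s^2}\,ds.
\]
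In the strip, the last factor is bounded by $C\min\{|s|^{-1},\delta^{-1}|s|^{-2}\}\le C\delta^{-\varepsilon}|s|^{-1-\varepsilon}$. As $\Lambda_k=o(k^2)$, we may move the contour to $\Re s=\sigma$. We obtain
\[
\Psi_\delta(T)=\sum_i\frac{e^{\mu_iT}}{\mu_i}+O\bigl(\delta e^{hT}+\delta^{-\varepsilon}e^{\sigma T}\bigr).
\]
Take $\delta=e^{-hT}$ and use $\Psi_\delta(T-\delta)\le\Psi(T)\le\Psi_\delta(T)$. This gives
\[
\Psi(T)=\sum_i\frac{e^{\mu_iT}}{\mu_i}+O\bigl(e^{(\frac12+3\varepsilon)hT}\bigr).
\]
Finally,
\[
\int_0^T\frac{d\Psi(t)}{t}=\sum_{m\ge1}\frac{\pi(T/m)}{m}=\pi(T)+O(Te^{hT/2}).
\]
Integration by parts now gives (2), because the poles with $\Re\mu_i\le(\frac12+\varepsilon')h$ can be absorbed in the error term.
\end{proof}

\section{The lower bound}\label{sec:lower}

Fix a smooth function $\vartheta:\real\to[0,1]$ that is supported in $[-2,2]$ and equals $1$ on $[-1,1]$. Put
\[
W(T,b)=\sum_\gamma\vartheta(|\gamma|-T)\,e^{-ib|\gamma|}.
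\]
For $0<\varepsilon<1/6$, we consider the following condition on $f\in C^1_+$.
\begin{itemize}
\item[$(B_\varepsilon)$] For infinitely many integers $T>0$, there is $b\in[e^{\varepsilon h(f)T/2},e^{\varepsilon h(f)T}]$ such that $|W(T,b)|\ge e^{(\frac12-\varepsilon)h(f)T}$.
\end{itemize}

\begin{prop}\label{pr:B}
There is $C_2=C_2(\ell,\kappa)$ such that, if $d\ge\exp(C_2\varepsilon^{-3})$, almost every $f\in f_0+\cG$ with $0<\max f<\kappa\min f$ satisfies $(B_\varepsilon)$.
\end{prop}

\begin{proof}
We use $f_*$, $f_\bt$, $h$, $\lambda$ and $\chi$ as in the proof of Proposition \ref{pr:A}. Put $\beta=\varepsilon/20$ and $X=e^{hT}$, with $T$ large. If $\gamma$ passes through a point $x$ of least period $n$, put $v_\gamma=G^{(n)}(x)$. Its period for the roof function $f_\bt$ is $|\gamma|_\bt=|\gamma|_0+\bt\cdot v_\gamma$.

Let $\Gamma_T$ be the set of $\gamma$ with $\bigl||\gamma|_\bt-T\bigr|\le2$ for some $\bt\in\supp\chi$. Let $\eta$ be $\beta$ times a small constant depending on $\lambda$. If $\supp\chi$ is small, every $\gamma\in\Gamma_T$ satisfies
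\[
n\le2hT/\lambda,\qquad|v_\gamma|\le CT,\qquad|\gamma|_0\le(1+\eta)T.
\]
Apply Theorem \ref{th:sep} with $\varphi=-hf_*/2$, for which $P(2\varphi)=0$. On the orbits in $\Gamma_T$ we have $e^{\varphi^{(n)}}\ge X^{-(1+\eta)/2}$. Using (N1) and summing over $n$, we obtain
\begin{equation}\label{eq:fourth}
\E\,\Bigl|\sum_{\gamma\in\Gamma_T}e^{iR\xi\cdot v_\gamma}\Bigr|^4\le X^{2+\beta}\qquad\text{for }|R|\ge X^\beta.
\end{equation}

Call a pair in $\Gamma_T^2$ \emph{close} if $|v_\gamma-v_{\gamma'}|\le X^{-\beta}$, and \emph{distant} otherwise. By (N3), there are at most $X^{1+\beta}$ close pairs. For $X^{-4\beta}\le|r|\le1$, apply (\ref{eq:fourth}) with $R=X^{5\beta}$ and with $R=rX^{5\beta}$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:quad}
\#\bigl\{(\gamma_i)\in\Gamma_T^4:\ |v_{\gamma_1}-v_{\gamma_2}-r(v_{\gamma_3}-v_{\gamma_4})|\le X^{-5\beta}\bigr\}\le2X^{2+\beta}.
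\end{equation}

Put $B=X^{18\beta}$, $\mathcal K(b)=\max\{0,1-|b|/B\}$ and $\mathcal I=\{b:X^{14\beta}\le|b|\le B\}$. Expand $|W(T,b)|^2=W_{\mathrm{cl}}+W_{\mathrm{di}}$ into the sums over close and distant pairs. Let $N_\bt(T)$ be the number of $\gamma$ with $\bigl||\gamma|_\bt-T\bigr|\le1$. The Fourier transform of $\mathcal K$ is non-negative, so keeping only the diagonal pairs gives $\int_\real\mathcal KW_{\mathrm{cl}}\,db\ge BN_\bt(T)$. Hence
\begin{equation}\label{eq:close}
\int_{\mathcal I}\mathcal KW_{\mathrm{cl}}\,db\ge BN_\bt(T)-2BX^{1-3\beta}.
\end{equation}

Next let $D(\bt)=\int_{\mathcal I}\mathcal KW_{\mathrm{di}}\,db$. We expand $\int\chi|D|^2d\bt$ as a sum over two distant pairs $(\gamma_1,\gamma_2)$, $(\gamma_3,\gamma_4)$ and an integral over $(b,b')\in\mathcal I^2$. By integration by parts in $\bt$, each integrand is $O_N(T^N(1+|z|)^{-N})$ for every $N\ge0$, where
\[
z=b(v_{\gamma_1}-v_{\gamma_2})-b'(v_{\gamma_3}-v_{\gamma_4}).
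\]
The region $|z|>X^\beta$ therefore contributes $O(1)$ in total. In the remaining region we may assume $|b'|\le|b|$, by symmetry. Then $X^{-4\beta}\le|b'/b|\le1$, and we round $b'/b$ to a point $r$ of an $X^{-6\beta}$-net in this range. The quadruple is counted in (\ref{eq:quad}) for this $r$. So at most $CX^{2+7\beta}$ quadruples occur. For each of them and each $b$, the variable $b'$ is confined to an interval of length $2X^{2\beta}$, because $(\gamma_3,\gamma_4)$ is distant. Thus
\[
\int\chi|D|^2\,d\bt\le CBX^{2+9\beta}=CB^2X^{2-9\beta}.
\]
By the Borel--Cantelli lemma, for almost every $\bt$ near $0$, we have $|D(\bt)|\le BX^{1-3\beta}$ for all large integers $T$.

For small $\bt$ we have $h(f_\bt)>(1-\beta)h$. As $h(f_\bt)$ is the abscissa of convergence of $\sum e^{-s|\gamma|_\bt}$, we get $N_\bt(T)\ge X^{1-\beta}$ for infinitely many integers $T$. Since $\int\mathcal K\,db=B$, it follows from (\ref{eq:close}) that $\max_{\mathcal I}|W(T,\cdot)|^2\ge X^{1-2\beta}$ for infinitely many $T$. For small $\bt$, this implies $(B_\varepsilon)$.
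\end{proof}

\begin{lem}\label{lm:omega}
If $f$ satisfies $(B_\varepsilon)$, then $\theta(f)\ge(\frac12-2\varepsilon)h(f)$. If $f$ is real-analytic and satisfies $(B_\varepsilon)$ for arbitrarily small $\varepsilon$, then $\zeta_f$ has infinitely many poles in $\Re s>\sigma$ for every $\sigma<h(f)/2$.
\end{lem}

\begin{proof}
Let $h=h(f)$, and let $b$ be in the range given in $(B_\varepsilon)$. Insert (\ref{eq:theta}) in $W(T,b)=\int\vartheta(t-T)e^{-ibt}\,d\pi(t)$. By repeated integration by parts, each of the finitely many main terms contributes $O_N(e^{CT}b^{-N})=O(1)$. The error term contributes $O(be^{\theta T})$. So $(B_\varepsilon)$ forces $\theta\ge(\frac12-2\varepsilon)h$.

For real-analytic $f$, the function $\zeta_f$ is a quotient of two entire functions of finite order, by the theorem of Ruelle and Fried \cite{Ru76,Fried}. Suppose that it has finitely many poles in $\Re s>\sigma$, where we may assume $h/3<\sigma<h/2$. It has no zeros there. Fix $\sigma'\in(\sigma,h/2)$ such that no pole has real part $\sigma'$ or $2\sigma'$. By Hadamard's factorization, $\zeta_f'/\zeta_f=O(|s|^{m})$ for some $m$ when $\Re s\ge\sigma'$ and $|\Im s|$ is large. The series $\mathcal P(s)=\sum_\gamma|\gamma|e^{-s|\gamma|}$ differs from
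\[
-\frac{\zeta_f'}{\zeta_f}(s)+\frac{\zeta_f'}{\zeta_f}(2s)
\]
by a Dirichlet series that converges absolutely for $\Re s>h/3$. So $\mathcal P$ too has finitely many poles and polynomial growth in $\Re s\ge\sigma'$. Move the contour in
\[
W(T,b)=\frac1{2\pi i}\int_{\Re s=2h}\mathcal P(s)\Bigl(\int\frac{\vartheta(t-T)}{t}\,e^{(s-ib)t}\,dt\Bigr)ds
\]
to $\Re s=\sigma'$. The residues are $O(1)$ as before, and we get $W(T,b)=O(b^{m}e^{\sigma'T})$. This contradicts $(B_\varepsilon)$ once $(m+1)\varepsilon h<h/2-\sigma'$.
\end{proof}

\section{Proof of Theorems \ref{th:finite} and \ref{th:infinite}}\label{sec:end}

Let $C_3=\max\{C_1,C_2\}$, with the constants of Propositions \ref{pr:A} and \ref{pr:B}.

\begin{proof}[Proof of Theorem \ref{th:finite}]
Put $\varepsilon_0=(C_3/\log d)^{1/3}$ and $\varepsilon=6\varepsilon_0$. If $\varepsilon\ge1$, the three conclusions are trivial. Otherwise, almost every $f$ under consideration satisfies $(A_{\varepsilon_0})$ and $(B_{\varepsilon_0})$. The conclusions then follow from Lemmas \ref{lm:count} and \ref{lm:omega}.
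\end{proof}

\begin{proof}[Proof of Theorem \ref{th:infinite}]
The conditions $(A_\varepsilon)$ and $(B_\varepsilon)$ define Borel subsets of $C^1_+$. Fix a rational $\varepsilon\in(0,1/6)$ and an integer $\kappa\ge2$, and choose $d\ge\exp(C_3\varepsilon^{-3})$. Conditionally on $(t_k)_{k>d}$, the function $f$ has an absolutely continuous law on a translate of the effective space spanned by $g_1,\dots,g_d$. By Propositions \ref{pr:A} and \ref{pr:B} and Fubini's theorem, $f$ satisfies both conditions almost surely on the event $\{0<\max f<\kappa\min f\}$. We take the intersection over $\varepsilon$ and the union over $\kappa$, and apply Lemmas \ref{lm:count} and \ref{lm:omega}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} J.~Bourgain and S.~Dyatlov. Spectral gaps without the pressure condition. \emph{Ann. of Math. (2)}, 187:825--867, 2018.

\bibitem{Buser} P.~Buser. \emph{Geometry and spectra of compact Riemann surfaces}. Birkh\"auser, Boston, 1992.

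\bibitem{CD} A.~Cohen and S.~Dyatlov. A $1/40$ spectral gap for surfaces with $\delta=1/2$. arXiv:2609.30261.

\bibitem{Dol} D.~Dolgopyat. On decay of correlations in Anosov flows. \emph{Ann. of Math. (2)}, 147:357--390, 1998.

\bibitem{Dor} J.~R. Dorronsoro. A characterization of potential spaces. \emph{Proc. Amer. Math. Soc.}, 95:21--31, 1985.

\bibitem{DZ} S.~Dyatlov and J.~Zahl. Spectral gaps, additive energy, and a fractal uncertainty principle. \emph{Geom. Funct. Anal.}, 26:1011--1094, 2016.

\bibitem{EH} S.~Eswarathasan and X.~Han. Fractal uncertainty principle for discrete Cantor sets with random alphabets. arXiv:2107.08276.

\bibitem{Faure} F.~Faure. Semiclassical origin of the spectral gap for transfer operators of a partially expanding map. \emph{Nonlinearity}, 24:1473--1498, 2011.

\bibitem{FW} F.~Faure and T.~Weich. Global normal form and asymptotic spectral gap for open partially expanding maps. \emph{Comm. Math. Phys.}, 356:755--822, 2017.

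\bibitem{Fried} D.~Fried. The zeta functions of Ruelle and Selberg.~I. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 19:491--517, 1986.

\bibitem{Furst} H.~Furstenberg. Ergodic fractal measures and dimension conservation. \emph{Ergodic Theory Dynam. Systems}, 28:405--422, 2008.

\bibitem{GS} R.~Gao and W.~Shen. Low complexity of optimizing measures over an expanding circle map. arXiv:2206.05467.

\bibitem{Gossart} L.~Gossart. Flat traces for a random partially expanding map. arXiv:1902.00270.

\bibitem{Haydn} N.~Haydn. Meromorphic extension of the zeta function for Axiom A flows. \emph{Ergodic Theory Dynam. Systems}, 10:347--360, 1990.

\bibitem{HSY} B.~R. Hunt, T.~Sauer, and J.~A. Yorke. Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. \emph{Bull. Amer. Math. Soc. (N.S.)}, 27:217--238, 1992.

\bibitem{JN} D.~Jakobson and F.~Naud. On the critical line of convex co-compact hyperbolic surfaces. \emph{Geom. Funct. Anal.}, 22:352--368, 2012.

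\bibitem{NTW} Y.~Nakano, M.~Tsujii, and J.~Wittsten. The partial captivity condition for $\mathrm U(1)$ extensions of expanding maps on the circle. \emph{Nonlinearity}, 29:1917--1925, 2016.

\bibitem{Naud} F.~Naud. Entropy and decay of correlations for real analytic semi-flows. \emph{Ann. Henri Poincar\'e}, 10:429--451, 2009.

\bibitem{PP83} W.~Parry and M.~Pollicott. An analogue of the prime number theorem for closed orbits of Axiom A flows. \emph{Ann. of Math. (2)}, 118:573--591, 1983.

\bibitem{PP90} W.~Parry and M.~Pollicott. Zeta functions and the periodic orbit structure of hyperbolic dynamics. \emph{Ast\'erisque}, 187--188, 1990.

\bibitem{PS} M.~Pollicott and R.~Sharp. Exponential error terms for growth functions on negatively curved surfaces. \emph{Amer. J. Math.}, 120:1019--1042, 1998.

\bibitem{Ru76} D.~Ruelle. Zeta-functions for expanding maps and Anosov flows. \emph{Invent. Math.}, 34:231--242, 1976.

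\bibitem{Ru90} D.~Ruelle. An extension of the theory of Fredholm determinants. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 72:175--193, 1990.

\bibitem{Ts08} M.~Tsujii. Decay of correlations in suspension semi-flows of angle-multiplying maps. \emph{Ergodic Theory Dynam. Systems}, 28:291--317, 2008.

\bibitem{Ts18} M.~Tsujii. The error term of the prime orbit theorem for expanding semiflows. \emph{Ergodic Theory Dynam. Systems}, 38:1954--2000, 2018.

\end{thebibliography}

\end{document}
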